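# Random line bundles and the strong Novikov conjecture in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximal strong Novikov conjecture is known, for every discrete group, on products of real cohomology classes of degree at most two. We prove it for expectations of products of classes of degree at most two whose coefficients are random variables. This includes inner products of such classes with coefficients in any orthogonal representation. We then prove the conjecture for all three-dimensional Poincaré duality groups, and for the fundamental class of every four-dimensional one. In particular, the Novikov conjecture holds for the fundamental group of every closed orientable aspherical 4-manifold with first Betti number zero.

## 1. Introduction

Let $\Gamma$ be a countable group, let $C^*\Gamma$ be its **maximal** C\*-algebra, and let
$$\mu\colon K_*(B\Gamma)\longrightarrow K_*(C^*\Gamma)$$
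be the assembly map. Call $c\in H^*(\Gamma;\mathbb R)$ a *Novikov class* if $\langle c,\operatorname{ch}h\rangle=0$ for every $h\in\ker\mu$. The strong Novikov conjecture says that $\mu$ is rationally injective, or equivalently that every class is a Novikov class. The higher signature attached to a homogeneous Novikov class is an oriented homotopy invariant, because the image under $\mu$ of the signature operator is one [K, HiSk].

### Previous results

The conjecture is known under geometric hypotheses on the group, for example hyperbolicity [CM] or coarse embeddability in Hilbert space [STY]. There are also results for classes with a special geometric origin, such as the Lipschitz classes of [CGM].

For an arbitrary group and without such geometric input, the best result has been the theorem of Hanke and Schick [HS]: *the subring generated by $H^1(\Gamma;\mathbb R)$ and $H^2(\Gamma;\mathbb R)$ consists of Novikov classes.* The consequence for higher signatures is due to Connes–Gromov–Moscovici [CGM] and Mathai [M]. Fukumoto [F] studied this theorem for proper actions of locally compact groups, and Antonini–Buss–Engel–Siebenand [ABES] extended it to smaller completions. Neither extension enlarges the subring for discrete groups.

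Recent work shows that the setting matters. For the reduced algebra, rational injectivity fails already in degree two [O1], and the maximal coarse analogue is false as well [O2]. The predicted obstruction to positive scalar curvature has been proved for all groups [MWXYZ], by a deformation of metrics which does not establish injectivity of $\mu$ or homotopy invariance.

### New results

Let $\Gamma$ act on a probability space $\Omega$, preserving the measure. Put
$$\mathcal L=\bigcap_{q<\infty}L^q(\Omega;\mathbb R).$$
This is a commutative algebra with a $\Gamma$-action. Expectation induces a map $\mathbb E\colon H^*(\Gamma;\mathcal L)\to H^*(\Gamma;\mathbb R)$.

**Theorem A.** *Let $\Gamma$ be any countable group and $k\ge0$. If $c_1,\dots,c_k\in H^*(\Gamma;\mathcal L)$ each have degree one or two, then $\mathbb E(c_1\smile\dots\smile c_k)$ is a Novikov class.*

*In particular, let $\mathcal H$ be an orthogonal representation of $\Gamma$, and let $a,b\in H^*(\Gamma;\mathcal H)$ each have degree one or two. Then the class $\langle a\smile b\rangle\in H^*(\Gamma;\mathbb R)$ formed with the inner product is a Novikov class.*

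The case where $\Omega$ is a point is the theorem of [HS]. Since $\mathbb E$ is not multiplicative, Theorem A also reaches classes that are not products of real classes. For example, an aspherical homology 4-sphere [RT] has no real cohomology in degrees one and two. Its Euler characteristic is $2$, so it has a nonzero $\ell^2$-harmonic 2-chain, and Section 5 shows that its top class has the form $\langle a\smile b\rangle$.

Write $PD_n$ for "$n$-dimensional Poincaré duality group over $\mathbb Z$". Finite presentation is not assumed. Fundamental groups of closed aspherical $n$-manifolds are examples, and for $n=4$ there are others [O3].

**Theorem B.**

1. *For every $PD_3$ group, $\mu$ is rationally injective.*
2. *For every $PD_4$ group, $\mu\colon K_0(B\Gamma)\to K_0(C^*\Gamma)$ is rationally injective. If also $H^3(\Gamma;\mathbb Q)=0$, for instance if $\Gamma$ is orientable and $b_1(\Gamma)=0$, then $\mu$ is rationally injective in both degrees.*

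The following is an immediate consequence.

**Corollary C.** *The Novikov conjecture on higher signatures holds for all $PD_3$ groups and for all $PD_4$ groups with $H^3(\Gamma;\mathbb Q)=0$. For an arbitrary $PD_4$ group, it holds for all manifolds of dimension $\not\equiv3\pmod4$ with that fundamental group. The Rosenberg index of every closed smooth aspherical spin 4-manifold has infinite order in $K_0(C^*\Gamma)$.*

To my knowledge these conclusions were previously available only under further hypotheses on the group. One case in dimension four is **not** settled here: degree-three classes of $PD_4$ groups that are not covered by Theorem A.

### Method and credit

As in [G, M, HS], we scale a 2-cocycle by a small parameter $t$ and show that a polynomial in $t$ vanishes. Our cocycle is an unbounded random variable, so the resulting bundle need not be almost flat for any $t>0$. However, its curvature is large only with probability $O(t^\infty)$. We divide out such errors to obtain a representation of $\Gamma$, adapting the quotient construction of [HS], and we prove an index formula in the quotient.

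For a $PD_4$ group, we consider the Laplacian on $\ell^2$ 2-chains. If zero is in its spectrum, an ultrapower argument of the kind used in [Sh] reduces Theorem B to Theorem A. Otherwise, unless the group is hyperbolic, we find a loop with a very diffuse filling, and the Poincaré dual of this filling is the curvature of an almost flat line bundle.

Linking with a curve is familiar from work on scalar curvature, for example [CL]. I also recall a suggestion of Gromov, in that context, to use $L^2$-harmonic 2-forms as curvature forms.

## 2. Preliminaries

We write $\mathrm i=\sqrt{-1}$. Every finite complex is a retract of a closed oriented smooth manifold, namely the double of a regular neighbourhood in Euclidean space. So every element of $K_*(B\Gamma)$ has the form $\nu_*h$, where $X$ is such a manifold, $\nu\colon X\to B\Gamma$ is a map, and $h\in K_*(X)$.

Let $\tilde X\to X$ be the induced $\Gamma$-cover. Choose a finite open cover $U_1,\dots,U_N$ of $X$ with sections $s_i\colon U_i\to\tilde X$. Define locally constant functions $g_{ij}\colon U_i\cap U_j\to\Gamma$ by $s_i=g_{ij}s_j$. Choose real $\varphi_i\in C_c^\infty(U_i)$ such that the functions $\rho_i=\varphi_i^2$ sum to $1$. The Mishchenko projection is
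$$p=(\varphi_i\varphi_jg_{ij})_{i,j}\in M_N(C(X)\otimes C^*\Gamma).$$
By definition, $\mu(\nu_*h)$ is the index pairing $\langle[p],h\rangle$.

**Lemma 2.1.** *Let $\theta$ be the top cohomology class of $\mathbb Z^r$. If $c\times\theta$ is a Novikov class of $\Gamma\times\mathbb Z^r$, then $c$ is a Novikov class of $\Gamma$.*

*Proof.* If $\mu(h)=0$, then $\mu(h\times[T^r])=\mu(h)\times\mu[T^r]=0$. Moreover $\langle c\times\theta,\operatorname{ch}(h\times[T^r])\rangle=\pm\langle c,\operatorname{ch}h\rangle$. ∎

We use the following standard results.

* **Künneth theorem** [Bl, §23]. For any C\*-algebra $Q$, the product map $K^*(X)\otimes K_*(Q)\to K_*(C(X)\otimes Q)$ is a rational isomorphism.
* **Gaussian construction** [BHV, §A.7]. For an orthogonal representation $\mathcal H$, there are a measure-preserving action on a probability space $\Omega$ and an equivariant linear isometry $\mathcal H\to L^2(\Omega;\mathbb R)$ whose image consists of Gaussian variables.
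* **Hyperbolic groups** [CM, MY]. For a hyperbolic group, the reduced assembly map is rationally injective, and hence so is $\mu$.

## 3. An index formula modulo negligible errors

Let $M_t$, for $0<t\le1$, be von Neumann algebras with faithful normal tracial states $\tau$. We write $\|\cdot\|_q$ for the noncommutative $L^q$ norms, and extend $\tau$ to matrices by summing diagonal entries. The notation $O(t^\infty)$ means $O(t^r)$ for every $r$. Let $\mathcal R$ be the vector space of complex functions on $(0,1]$ modulo those that are $O(t^\infty)$.

For a closed manifold $X$, we define three algebras of families.

* $\mathcal B(X)$ is the C\*-algebra of all uniformly norm-bounded families $b_t(x)\in M_t$. No continuity is required.
* $\mathcal N(X)\subset\mathcal B(X)$ is the ideal of *negligible* families, those with $\sup_x\|b_t(x)\|_1=O(t^\infty)$.
* $\mathcal S(X)\subset\mathcal B(X)$ consists of the families such that, for every $q<\infty$, the map $x\mapsto b_t(x)$ is smooth into $L^q(M_t)$, with each derivative bounded uniformly in $t$. It is a \*-algebra by Hölder's inequality.

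Put $Q(X)=\mathcal B(X)/\overline{\mathcal N(X)}$, using the norm closure, and write $[b]$ for the class of $b$. Put $Q=Q(\mathrm{point})$. Let $A(X)$ be the closure of the image of $\mathcal S(X)$ in $Q(X)$. Scalar functions and families constant in $x$ give a \*-homomorphism $C(X)\otimes Q\to A(X)$.

**Lemma 3.1.** *The following statements hold, also for matrices.*

1. *If $b\in\mathcal B(X)$ is self-adjoint and a continuous function $f$ vanishes near the spectrum of $[b]$, then $f(b)$ is negligible.*
2. *If $b\in\mathcal S(X)$ is self-adjoint and $f$ is smooth, then $f(b)\in\mathcal S(X)$.*
3. *If $b\in\mathcal S(X)$ is negligible, then all its derivatives are $O(t^\infty)$ in every $L^q$ with $q<\infty$, uniformly on $X$.*

*Proof.* (1) Choose a continuous $f_1$ that vanishes on the spectrum of $[b]$ and satisfies $ff_1=f$. Then $[f_1(b)]=0$, so some negligible $n$ satisfies $\|f_1(b)-n\|<1$. Hence
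$$f(b)=f(b)\,n\,(1-f_1(b)+n)^{-1}$$
is negligible.

(2) We may assume that $f$ has compact support. A derivative of order $r$ of a product of $m$ factors is a sum of $m^r$ terms, each with at most $r$ differentiated factors. Estimate those factors in $L^{rq}$ and the others in operator norm.

Applied to the powers $b^m$, this shows that the exponential series for $e^{\mathrm i\xi b}$ converges in every $C^r(X;L^q)$ norm, uniformly in $t$ and locally uniformly in $\xi$. Applied to $(e^{\mathrm i\xi b/m})^m$ with $m=1+\lceil|\xi|\rceil$, whose factors are unitary, it bounds that norm by a constant times $(1+|\xi|)^r$. Fourier inversion now gives $f(b)\in\mathcal S(X)$.

(3) Use $\|b\|_q^q\le\|b\|_1\|b\|^{q-1}$, followed by the interpolation inequality $\|b\|_{C^r}^2\le C\|b\|_{C^0}\|b\|_{C^{2r}}$. The latter holds for Banach-valued functions with the same constant as for scalar functions. ∎

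Suppose that $e\in M_n(\mathcal S(X))$ and that $e^2-e$ is negligible. Define a family of differential forms by
$$\operatorname{ch}(e)=\sum_k\frac1{k!}\Big(\frac{\mathrm i}{2\pi}\Big)^k\tau\big(e\,(de)^{2k}\big).$$
By Lemma 3.1(3), up to errors that are $O(t^\infty)$ in every $L^q$, the element $2e-1$ has square $1$ and anticommutes with $de$. The trace property then gives $\tau((de)^{2k+1})=O(t^\infty)$. Thus
$$d\operatorname{ch}(e)=O(t^\infty)\quad\text{uniformly on }X.\tag{3.1}$$

Now let $X$ be oriented and let $\kappa$ be a closed form on $X$. Fix a smooth real function $\chi$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Given a projection $P\in M_n(A(X))$, choose a self-adjoint $b\in M_n(\mathcal S(X))$ with $\|[b]-P\|<1/4$. By Lemma 3.1, $\chi(b)$ lies in $M_n(\mathcal S(X))$ and is idempotent modulo negligible families. Put
$$I_\kappa(P)=\int_X\operatorname{ch}(\chi(b))\wedge\kappa\ \in\mathcal R.$$

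This does not depend on $b$. Given two choices $b_0$ and $b_1$, the family $b_0\cos^2s+b_1\sin^2s$ on $X\times S^1$ has class within $1/4$ of the pullback of $P$. Apply (3.1) on $X\times S^1$, and then Stokes' theorem on $X\times[0,\pi/2]$.

The same $b$ serves for all projections near $P$, so $I_\kappa$ is homotopy invariant. It is also additive on block sums. It therefore defines a homomorphism $K_0(A(X))\to\mathcal R$, and hence a homomorphism
$$I_\kappa\colon K_0(C(X)\otimes Q)\to\mathcal R.$$
When $X$ is a point and $\kappa=1$, we call this homomorphism $T\colon K_0(Q)\to\mathcal R$.

**Proposition 3.2.** *Let $h\in K_0(X)$, and let $\kappa$ be a closed form with $\langle\,\cdot\,,\operatorname{ch}h\rangle=\int_X(\cdot)\wedge\kappa$. Then*
$$T\langle\xi,h\rangle=I_\kappa(\xi)\qquad\text{for all }\xi\in K_0(C(X)\otimes Q).$$

*Proof.* The algebra $\mathcal B(\mathrm{point})=\prod_tM_t$ is a finite von Neumann algebra. So every matrix $b$ over it can be written $u|b|$ with $u$ unitary, and every unitary is an exponential. It follows that unitary matrices over $Q$ lift to exponentials, and $K_1(Q)=0$.

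The group $\mathcal R$ is torsion-free. By the Künneth theorem it therefore suffices to take $\xi=[E\otimes P]$, where $E$ is a smooth matrix projection on $X$ and $P$ is a projection over $Q$. Let $b$ be a self-adjoint lift of $P$. Then $\chi(E\otimes b)=E\otimes\chi(b)$, and its Chern form is $\operatorname{ch}(E)\,\tau(\chi(b))+O(t^\infty)$. Both sides of the formula equal $\langle[E],h\rangle\,T[P]$. ∎

## 4. Proof of Theorem A

The statement about $\mathcal H$ follows from the first statement by the Gaussian construction. Indeed, Gaussian variables lie in $\mathcal L$, and the inner product becomes the expectation of the product.

For each $c_j$ of degree one, add a factor $\mathbb Z$ to the group, acting trivially on $\Omega$, and multiply $c_j$ by the generator of $H^1(\mathbb Z;\mathbb R)$. By Lemma 2.1 we may thus assume that all $c_j$ have degree two. These classes commute, so by polarization it suffices to treat the powers of a single class $c\in H^2(\Gamma;\mathcal L)$.

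Let $h\in K_0(X)$ satisfy $\mu(\nu_*h)=0$, and choose $\kappa$ as in Proposition 3.2. We must show that $\langle\nu^*\mathbb E(c^k),\operatorname{ch}h\rangle=0$ for all $k\ge0$.

**Step 1: a representation of $\Gamma$.** Represent $c$ by a normalized cocycle $c\colon\Gamma^2\to\mathcal L$. Let $M_t$ be the twisted von Neumann crossed product generated by $L^\infty(\Omega)$ and unitaries $u_g$, with
$$u_gau_g^*=g\cdot a,\qquad u_gu_{g'}=e^{\mathrm itc(g,g')}u_{gg'},\qquad\tau(au_g)=\delta_{g,1}\,\mathbb Ea.$$

For $\Psi\in\mathcal L$ and $\varepsilon>0$, Markov's inequality gives $\mathbb P(t|\Psi|>\varepsilon)=O(t^\infty)$. Splitting $\Omega$ into this event and its complement shows that, for real random variables $\psi(x)$,
$$e^{\mathrm it\psi(x)}-1\in\overline{\mathcal N(X)}\quad\text{whenever }|\psi(x)|\le\Psi\text{ for all }x.\tag{4.1}$$
In particular, $g\mapsto[u_g]$ is a unitary representation in $Q$. It extends to a \*-homomorphism $\pi\colon C^*\Gamma\to Q$. By Proposition 3.2,
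$$I_\kappa(\pi(p))=T\big(\pi_*\mu(\nu_*h)\big)=0.\tag{4.2}$$

**Step 2: an exact lift of $\pi(p)$.** Put $c_{ijk}=c(g_{ij},g_{jk})$. The cocycle identity reads
$$g_{ij}c_{jkl}-c_{ikl}+c_{ijl}-c_{ijk}=0.$$
On $U_i\cap U_j$, define
$$\psi_{ij}=-\sum_l\rho_l\,c_{ijl},\qquad v_{ij}=e^{\mathrm it\psi_{ij}}u_{g_{ij}}.$$
Then $\psi_{ij}+g_{ij}\psi_{jk}+c_{ijk}=\psi_{ik}$, so the unitaries $v_{ij}$ satisfy $v_{ij}v_{jk}=v_{ik}$. Hence $e=(\varphi_i\varphi_jv_{ij})_{i,j}$ is a projection.

On the support of $\varphi_i\varphi_j$, the function $\psi_{ij}$ is a finite combination of elements of $\mathcal L$ with smooth coefficients. Therefore $e\in M_N(\mathcal S(X))$. By (4.1), $[e]$ is the image of $\pi(p)$ in $M_N(A(X))$. Since $\chi(e)=e$, equation (4.2) says that
$$\int_X\operatorname{ch}(e)\wedge\kappa=O(t^\infty).\tag{4.3}$$

**Step 3: the Chern form.** On $U_i$ we have $e=ww^*$, where $w$ is the column $(\varphi_jv_{ji})_j$ and $w^*w=1$. The connection form is
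$$w^*dw=\sum_j\rho_j\,v_{ij}\,dv_{ji}=\mathrm it\sum_{j,l}c_{ijl}\,\rho_j\,d\rho_l.$$
Its coefficients commute. So the curvature is $\mathrm it\omega_i$, where
$$\omega_i=\sum_{j,l}c_{ijl}\,d\rho_j\wedge d\rho_l.\tag{4.4}$$

The cocycle identity gives $\omega_i=g_{ij}\omega_j$. Thus the $\omega_i$ define a closed form $\omega$ with values in the local system associated with $\mathcal L$. Formula (4.4) is the usual Čech–de Rham representative of $\nu^*c$, up to a conventional sign. The de Rham isomorphism with local coefficients respects products, so $\mathbb E(\omega^k)$ represents $\pm\nu^*\mathbb E(c^k)$.

We now have $\operatorname{ch}(e)=\mathbb E\exp(-t\omega/2\pi)$. The left side of (4.3) is therefore the polynomial
$$\sum_k\pm\frac{t^k}{(2\pi)^kk!}\,\big\langle\nu^*\mathbb E(c^k),\operatorname{ch}h\big\rangle.$$
A polynomial that is $O(t^\infty)$ is zero. This proves Theorem A. ∎

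## 5. Poincaré duality groups

We use the following facts [Br, Chapter VIII]. An orientable $PD_n$ group has cohomological dimension $n$ and is of type $FP_\infty$. The cohomology $H^*(\Gamma;\mathbb Z\Gamma)$ is the trivial module $\mathbb Z$ in degree $n$ and is zero in other degrees. Cap product with the fundamental class $[\Gamma]$ is an isomorphism for every coefficient module. A non-orientable $PD_n$ group has $H^n(\Gamma;\mathbb R)=0$.

**Theorem 5.1.** *The top class of an orientable $PD_4$ group is a Novikov class.*

This implies Theorem B. Classes of degree at most two are Novikov classes by Theorem A, so part (2) follows at once. For part (1), apply Theorem 5.1 to $\Gamma\times\mathbb Z$ and use Lemma 2.1.

From now on, $\Gamma$ is an orientable $PD_4$ group, with the left-invariant word metric $d$ of a finite generating set. Choose a resolution $F_*\to\mathbb Z$ by finitely generated free left $\mathbb Z\Gamma$-modules, such that $F_1\to F_0$ is the chain complex of the Cayley graph. Fix bases. If $e$ is a basis element, call $ge$ a *cell located at $g$*.

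Let $\ell^2F_j$ be the real Hilbert space with the $j$-cells as orthonormal basis. Consider the following condition: there is a constant $C$ such that
$$\|y\|^2\le C\big(\|\partial y\|^2+\|\partial^*y\|^2\big)\qquad\text{for all }y\in\ell^2F_2.\tag{5.1}$$

**Proof of Theorem 5.1 when (5.1) fails.** Choose unit vectors $y_n$ with $\partial y_n\to0$ and $\partial^*y_n\to0$. Let $\mathcal H$ be a Hilbert space ultrapower of the real regular representation, along a nonprincipal ultrafilter. The boundary maps are finite matrices over $\mathbb Z\Gamma$. So $(y_n)$ defines a unit vector $y\in\mathcal H\otimes_\Gamma F_2$ with $\partial y=0$ and $\partial^*y=0$. We may replace $\mathcal H$ by the separable subrepresentation generated by the coordinates of $y$.

The adjoint of the chain complex $\mathcal H\otimes_\Gamma F_*$ is the cochain complex $\operatorname{Hom}_\Gamma(F_*,\mathcal H)$. Thus $y$ defines both a class $[y]\in H_2(\Gamma;\mathcal H)$ and a class $a\in H^2(\Gamma;\mathcal H)$, and their pairing is $\|y\|^2=1$. By duality, $[y]=b\frown[\Gamma]$ for some $b\in H^2(\Gamma;\mathcal H)$. Then $\langle a\smile b\rangle$ takes the value $\pm1$ on $[\Gamma]$, so it spans $H^4(\Gamma;\mathbb R)$. It is a Novikov class by Theorem A. ∎

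Hyperbolic groups are covered by [CM, MY]. It remains to treat the case where **(5.1) holds and $\Gamma$ is not hyperbolic**. We assume this for the rest of the paper.

## 6. The case of a spectral gap

We give $\mathbb R^2$ the maximum norm. The image of an edge path under a map $\Gamma\to\mathbb R^2$ means the polygon through the images of its vertices.

### 6.1. A short loop surrounding a large area

The next lemma is a form of the characterization of hyperbolicity by lengths of detours; compare [Bo].

**Lemma 6.1.** *For arbitrarily large integers $D$, there are an embedded edge loop $\gamma$ of length at most $24D$ and a proper 1-Lipschitz map $f\colon\Gamma\to\mathbb R^2$ with the following property. The polygon $f(\gamma)$ avoids the open triangle*
$$\Delta_D=\{(t_1,t_2):|t_2|<t_1<D\}$$
*and has winding number $\pm1$ around it.*

*Proof.* Call an edge path *taut* if the length of every subpath is at most three times the distance between its endpoints. Let $m$ be a vertex of a geodesic $[x,y]$ nearest to a vertex $z$. Then $[x,m]\cup[m,z]$ is taut. Indeed, for $u\in[x,m]$ and $w\in[m,z]$ we have $d(w,m)\le d(w,u)$, and so $d(u,m)+d(m,w)\le3d(u,w)$.

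Suppose that every geodesic lay within a fixed distance $D_0$ of every taut path with the same endpoints. Project consecutive vertices of the geodesic to nearest vertices of the taut path. The subpaths between consecutive projections have length at most $6D_0+3$ and cover the taut path. So the taut path would lie within $7D_0+3$ of the geodesic. By the previous paragraph, geodesic triangles would then be uniformly slim, contrary to our assumption.

Hence there are a geodesic $\sigma$ and a taut path $q$ with the same endpoints for which $D=\max_{o\in\sigma}d(o,q)$ is arbitrarily large. Here $o$ ranges over vertices; fix one attaining the maximum. Let $x_\pm$ be the vertices of $\sigma$ at distance $D$ from $o$ on either side. Let $x'_\pm$ be those at distance $2D$, or the endpoints of $\sigma$ if these come first.

Go from $x_+$ to $x'_+$ along $\sigma$, and then by a shortest path to $q$. Follow $q$ to a vertex nearest to $x'_-$, go to $x'_-$ by a shortest path, and continue along $\sigma$ to $x_-$. This path stays at distance at least $D$ from $o$. The part in $q$ joins points at distance at most $6D$, so the total length is at most $4D+18D=22D$. Erase its loops and add the segment $[x_-,x_+]$ of $\sigma$. This gives $\gamma$.

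Put $f=(d(o,\cdot),\ d(x_-,\cdot)-D)$. Along $[x_-,x_+]$, this map traces $(|s|,s)$ for $-D\le s\le D$. The rest of $\gamma$ is mapped into the half-plane $t_1\ge D$. The assertion follows. ∎

### 6.2. A cochain with small curvature

Let $W^j$ be the group of functions $\Gamma^{j+1}\to\mathbb Z$ that have finite support on each orbit of the diagonal left action. With the simplicial coboundary $\delta$, this is the standard complex computing $H^*(\Gamma;\mathbb Z\Gamma)$. Writing $Z^4$ for its 4-cocycles, we have an exact sequence of $\Gamma$-modules
$$0\to W^0\to W^1\to W^2\to W^3\to Z^4\to\mathbb Z\to0.$$
Since $F_*$ is free, the identity of $\mathbb Z$ lifts to equivariant maps
$$\Phi\colon F_j\to W^{4-j},\qquad\delta\Phi=\Phi\partial.$$
We extend $\Phi$ linearly to real chains. It has two properties that we need.

**(P1)** For a vertex $v$, the invariant cocycle $\sum_g\Phi(gv)$ generates $H^4(\Gamma;\mathbb Z)$. Indeed, summing over translates is the map induced by the augmentation $\mathbb Z\Gamma\to\mathbb Z$. This map is onto in degree four, because $\Gamma$ has cohomological dimension four.

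**(P2)** For every $n$ there is $R_n\ge1$ with the following property. Let $(x_0,x_1,x_2)$ be a triple of diameter at most $n$, and let $y$ be a real 2-chain whose coefficients are at most $\varepsilon$ in absolute value on all cells located within $R_n$ of $x_0$. Then $|\Phi(y)(x_0,x_1,x_2)|\le R_n\varepsilon$. This follows from equivariance, because for each of the finitely many basis elements $e$, the cochain $\Phi(e)$ is nonzero on only finitely many triples of diameter at most $n$.

**Proposition 6.2.** *For every $n\ge5$ there are a map $f_n\colon\Gamma\to\mathbb R^2$, an edge loop $\gamma$, a chain $z\in F_2$ with $\partial z=\gamma$, and a cochain $a\in W^1\otimes\mathbb R$, with the following properties. Put*
$$b=\Phi z-\delta a,\qquad V_n=f_n^{-1}([-2,2]^2).$$

1. *The map $f_n$ is proper and $1/n$-Lipschitz. In particular, $V_n$ is finite.*
2. *The polygon $f_n(\gamma)$ avoids $[-2,2]^2$ and has winding number $\pm1$ around it.*
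3. *On tuples in $V_n$ of diameter at most $n$, we have $|b|\le1/n$ and $\delta b=0$.*

*Proof.* Take $D$, $\gamma$ and $f$ from Lemma 6.1, and choose $z\in F_2$ with $\partial z=\gamma$. As $\gamma$ is embedded, $\|\gamma\|^2\le24D$. Apply (5.1) to the orthogonal projection of $z$ onto $(\partial\,\ell^2F_3)^\perp$. This projection has boundary $\gamma$, so its squared norm is at most $24CD$. By approximation, there is a finitely supported real 3-chain $w$ such that $y=z-\partial w$ satisfies
$$\|y\|^2\le48CD.$$
Put $a=\Phi w$. Then $b=\Phi y$.

For large $D$, the triangle $\Delta_D$ contains at least $\varepsilon_nD^2$ disjoint closed squares of radius $2n+R_n$, where $\varepsilon_n>0$ does not depend on $D$. For one of these squares $S$, the squares of the coefficients of $y$ on cells located in $f^{-1}(S)$ sum to at most $48C/(\varepsilon_nD)$. Take $D$ so large that this is at most $(nR_n)^{-2}$.

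Let $s_0$ be the centre of $S$, and put $f_n=(f-s_0)/n$. Then (1) and (2) hold, and (P2) gives the bound on $b$ in (3). Finally, $\delta b=\delta\Phi z$ takes integer values, and on the quadruples in question its absolute value is at most $4/n<1$. ∎

The data $\gamma,z,a,b$ depend on $n$, which we suppress.

### 6.3. A linking computation

By Thom's realization theorem, there are a closed oriented smooth 4-manifold $X$ and a map $\nu\colon X\to B\Gamma$ with $\nu_*[X]=m[\Gamma]$ and $m\ne0$. We use the notation of Section 2.

For $\tilde x\in\tilde X$ lying over $x\in U_i$, define $g_i=g_i(\tilde x)$ by $\tilde x=g_is_i(x)$. Then $g_ig_{ij}=g_j$. The sets $\{g_i(\tilde x):x\in\operatorname{supp}\varphi_i\}$ have uniformly bounded diameter. For a function $\eta$ on $\Gamma^{j+1}$, define a $j$-form on $\tilde X$ by
$$\widehat\eta=\sum\eta(g_{i_0},\dots,g_{i_j})\,\rho_{i_0}\,d\rho_{i_1}\wedge\dots\wedge d\rho_{i_j}.$$
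Then $d\widehat\eta=\widehat{\delta\eta}$, and $\widehat\eta$ has compact support when $\eta\in W^j\otimes\mathbb R$. By (P1),
$$\int_{\tilde X}\widehat{\Phi v}=\pm m\qquad\text{for every vertex }v.\tag{6.1}$$
The smooth map $\hat f_n=\sum_i\rho_if_n(g_i)$ is proper. It differs from $f_n(g_i)$ by $O(1/n)$ over the support of $\varphi_i$.

Let $J=(-1,1)^2$, and let $\Theta$ be a 2-form with compact support in $J$ and integral $1$.

**Lemma 6.3.** *For all large $n$, we have $\int_{\tilde X}\hat f_n^*\Theta\wedge\widehat b=\pm m$.*

*Proof.* Write $\Theta=d\vartheta$ on $\mathbb R^2$. Since $\delta b=\Phi\gamma$, Stokes' theorem turns the integral into $\int_{\tilde X}\hat f_n^*\vartheta\wedge\widehat{\Phi\gamma}$.

Let $v_0,\dots,v_r=v_0$ be the vertices of $\gamma$, and let $e_j$ be the edge from $v_j$ to $v_{j+1}$. Let $S_j$ be the open square of radius $1/2$ about $f_n(v_j)$. It is disjoint from $J$, so $\vartheta$ has a primitive $\theta_j$ on it. Choose these primitives successively so that $\theta_j=\theta_{j+1}$ on $S_j\cap S_{j+1}$. By Proposition 6.2(2), $\theta_r=\theta_0\pm1$.

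There are finitely many orbits of vertices and edges, and $\Phi$ is equivariant. So for large $n$, the map $\hat f_n$ sends the supports of $\widehat{\Phi e_j}$, $\widehat{\Phi v_j}$ and $\widehat{\Phi v_{j+1}}$ into $S_j\cap S_{j+1}$. Stokes' theorem gives
$$\int\hat f_n^*\vartheta\wedge\widehat{\Phi e_j}=\int(\theta_j\circ\hat f_n)\,\widehat{\Phi v_j}-\int(\theta_{j+1}\circ\hat f_n)\,\widehat{\Phi v_{j+1}}.$$
The sum over $j$ telescopes, and it equals $\pm m$ by (6.1). ∎

### 6.4. Detecting the index

Choose $h\in K_0(X)$ with $\operatorname{ch}h=m'[X]$ for some integer $m'\ne0$.

**Proposition 6.4.** *The class $\mu(\nu_*h)$ has infinite order.*

*Proof.* Put
$$B_n=B(\ell^2V_n),\qquad Q'=\prod_nB_n\Big/\bigoplus_nB_n,$$
where $\ell^2V_n$ is now complex. Projections over $Q'$ lift to sequences of projections. Their ranks define a homomorphism
$$\operatorname{rk}\colon K_0(Q')\to\prod_n\mathbb Z\Big/\bigoplus_n\mathbb Z.$$

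**Step 1: a homomorphism to $Q'$.** For each $n$, define unitaries on $\ell^2\Gamma$ by
$$(u_g\xi)(x)=e^{2\pi\mathrm i\,a(x,xg)}\,\xi(xg).$$
Since $\delta a+b$ is integral, $u_gu_{g'}$ equals $u_{gg'}$ followed by multiplication by the function $x\mapsto e^{-2\pi\mathrm i\,b(x,xg,xgg')}$.

For $\lambda\in C_0(J)$, extended by zero, let $\lambda_n$ be multiplication by $\lambda\circ f_n$. For fixed $\lambda,g,g'$, Proposition 6.2 shows that $\lambda_nu_g\in B_n$ for large $n$, and that
$$\|[\lambda_n,u_g]\|\to0,\qquad\|\lambda_n(u_gu_{g'}-u_{gg'})\|\to0.$$
As the $u_g$ are unitary, it follows also that $\|\lambda_n(u_g^*-u_{g^{-1}})\|\to0$. By the universal property of the maximal completion, we obtain a \*-homomorphism
$$\pi\colon C_0(J)\otimes C^*\Gamma\to Q',\qquad\pi(\lambda\otimes g)=[(\lambda_nu_g)_n].$$

Let $\beta\in K_0(C_0(J))$ be the Bott class, with Chern character $[\Theta]$. Define a \*-homomorphism
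$$\sigma\colon C_0(J)\to M_N(C(X)\otimes Q'),\qquad\sigma(\lambda)=\pi(\lambda\otimes p).$$
Naturality of the index pairing gives
$$\pi_*\big(\beta\times\mu(\nu_*h)\big)=\langle\sigma_*\beta,h\rangle.\tag{6.2}$$

**Step 2: an exact lift of $\sigma$.** The element $\sigma(\lambda)$ is represented by the matrices
$$(\varphi_i\varphi_j\lambda_nu_{g_{ij}})_{i,j}.\tag{6.3}$$
At a point $x\in X$, this matrix is block diagonal, with one block for each lift $\tilde x$. The block acts on the span of the vectors $\delta_i\otimes\delta_{g_i(\tilde x)}\in\mathbb C^N\otimes\ell^2\Gamma$ with $x\in U_i$. Its entries are
$$\varphi_i\varphi_j\,\lambda(f_n(g_i))\,e^{2\pi\mathrm i\,a(g_i,g_j)}.$$

Let $n$ be large and let $\tilde x\in\hat f_n^{-1}(J)$. The elements $g_i$ with $x\in\operatorname{supp}\varphi_i$ then lie in $V_n$ and form a set of diameter at most $n$. For these indices, put
$$v_{ij}=\exp2\pi\mathrm i\Big(a(g_i,g_j)+\sum_l\rho_l\,b(g_i,g_j,g_l)\Big).$$
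Since $\delta b=0$ on these elements and $\delta a+b$ is integral, we have $v_{ij}v_{jk}=v_{ik}$. So $\ell(\tilde x)=(\varphi_i\varphi_jv_{ij})_{i,j}$ is a rank-one projection in the block of $\tilde x$. It defines a smooth line bundle $L$ over $\hat f_n^{-1}(J)$. The computation leading to (4.4) shows that the first Chern form of $L$ is
$$\sum_{j,l}b(g_i,g_j,g_l)\,d\rho_j\wedge d\rho_l=\widehat b.$$
The equality holds because the left side does not depend on $i$.

Define
$$\sigma_n(\lambda)(x)=\sum_{\tilde x\mapsto x}\lambda(\hat f_n(\tilde x))\,\ell(\tilde x).$$
The sum is finite, and the projections in it are mutually orthogonal. So $\sigma_n$ is a \*-homomorphism $C_0(J)\to M_N(C(X)\otimes B_n)$. For the finitely many small $n$, put $\sigma_n=0$.

The blocks have size at most $N$. The uniform continuity of $\lambda$ and the bound $|b|\le1/n$ therefore show that the difference between $\sigma_n(\lambda)$ and (6.3) tends to zero in norm, uniformly on $X$. Hence $(\sigma_n)_n$ is a \*-homomorphism into $M_N(C(X)\otimes\prod_nB_n)$ that lifts $\sigma$.

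**Step 3: the value.** By its definition, $(\sigma_n)_*\beta\in K^0(X)$ is the direct image under the covering map of the compactly supported class $\hat f_n^*\beta\cdot[L]$ on $\hat f_n^{-1}(J)$. Its Chern character is obtained by summing over the sheets. By Lemma 6.3,
$$\langle(\sigma_n)_*\beta,h\rangle=m'\int_{\tilde X}\hat f_n^*\Theta\wedge\widehat b=\pm mm'$$
for all large $n$. Thus $\operatorname{rk}$ sends the element (6.2) to the class of a sequence of nonzero integers. This class has infinite order, and hence so does $\mu(\nu_*h)$. ∎

**End of the proof of Theorem 5.1.** Let $h'\in K_0(B\Gamma)$ lie in $\ker\mu$. By Theorem A, the components of $\operatorname{ch}h'$ in degrees zero and two vanish. So $h'$ is rationally a multiple of $\nu_*h$. By Proposition 6.4, that multiple is zero. This completes the proofs of Theorem 5.1 and Theorem B. ∎
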